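\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[lem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zh}{\Z[\frac12]}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title{Stability for Linear Groups of Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stability range conjectured by Bass, without assuming that the ring has many units. For every ring $A$ of stable rank $s$ we prove that $\Ho_d(\GL_n(A),\GL_{n-1}(A);\zh)=0$ for $d\leq n-s$. We prove that Bass's conjecture for Quillen's unstable $K$-groups holds rationally. We also show that it fails for $\Z$ at every odd prime, even if the range is weakened by an arbitrary constant.
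\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The unstable $K$-groups of a ring $A$ are the groups $K_{i,n}(A):=\pi_i(BE_n(A)^+)$, $i\geq2$, $n\geq3$, where $E_n(A)$ is the elementary group. They coincide with $\pi_i(B\GL_n(A)^+)$ when $E_n(A)$ is normal in $\GL_n(A)$. The stability conjecture of Bass \cite{bass}, read for Quillen's groups as in \cite{schl}, concerns the assertion
\begin{equation}\tag{$\mathrm{B}_s$}
K_{i,n-1}(A)\to K_{i,n}(A)\mbox{ is }
\begin{cases}\mbox{surjective for }n\geq i+s,\\ \mbox{bijective for }n\geq i+s+1.\end{cases}
\end{equation}
It predicts this with $s=\dim A+1$ for commutative noetherian rings. For general rings the corresponding value of $s$ is the stable rank $\sr(A)$. The counterpart in the homology of general linear groups is
\begin{equation}\tag{$\mathrm{H}_s$}
\Ho_d(\GL_n(A),\GL_{n-1}(A))=0\quad\mbox{for }d\leq n-s.
\end{equation}
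For rings with many units, such as algebras over infinite fields, $(\mathrm{H}_s)$ is due to Nesterenko and Suslin (\cite{ns}; see also \cite{guin}) and $(\mathrm{B}_s)$ to Schlichting (\cite{schl}; see \cite{ht} for fields of characteristic $0$). Suslin \cite{sus:stab} proved the analogue of $(\mathrm{B}_s)$ for Volodin's $K$-groups over all rings.

However, for homology and for Quillen's groups, the theorems valid for all rings (\cite{vdk}, \cite{sus:stab}) require $n$ to be about \emph{twice} the degree. Better ranges are known for special rings: see \cite{gkrw} for finite fields, \cite{kmp} for certain Euclidean domains, and \cite{lisun} for the rational cohomology of arithmetic groups. The result closest to ours is that of Bernard, Miller and Sroka \cite{bms}. They obtain a range of slope one for $\GL_n(A)$, with coefficients in $\zh$, when stably free $A$-modules are free and the complexes of partial bases are Cohen--Macaulay. This covers rings of stable rank $1$ and Euclidean domains. For Dedekind domains see also \cite{rw:ded}.

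Some restriction on the coefficients is necessary. The Schur multiplier of $\SL_4(\Z)$ contradicts $(\mathrm{B}_2)$ at the prime $2$ (\cite{vdk:schur}), and Wang \cite{wang} has shown that the optimal slope for the mod $2$ homology of $\GL_n(\F_2)$ and $\GL_n(\Z)$ is $2/3$. At primes $p\geq5$, a class found in \cite{bnp} shows that $\F_p$ misses the conjectured range by at least one. What remains is to decide, for general rings, whether the two ranges hold rationally, and whether they hold away from $2$, at least up to an additive constant.

In this article we answer these questions.
\begin{enumerate}
\item With coefficients in $\zh$, $(\mathrm{H}_s)$ holds for \emph{every} ring of stable rank $s$. If $2\in A^\times$ it holds integrally (Theorem \ref{thm:gl}).
\item After tensoring with $\Q$, $(\mathrm{B}_s)$ holds for every ring, with $s=\max(2,\sr(A))$, and Bass's conjecture holds for all commutative noetherian rings of finite Krull dimension (Theorem \ref{thm:rat}, Corollary \ref{cor:bass}).
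\item If $p$ is an odd prime, there is \emph{no} $s$ for which $(\mathrm{B}_s)$ holds $p$-locally for $\Z$, or for any other ring mapping onto $\F_p$ (Theorem \ref{thm:fail}, Corollary \ref{cor:fail}).
\end{enumerate}

Our proof of (1) resembles the approach of Cuitun Coronado and Hutchinson \cite{ch} in rank two. They use the hyperhomology spectral sequence of a complex of unimodular rows over an arbitrary commutative ring. They keep the full homology of the triangular stabilizers, and analyze its unipotent part with the few units that are available \cite[Sections 3 and 5]{ch}. We too analyze the unipotent part, in all ranks, using only the unit $-1$.

In Section \ref{sec:l} we set up the spectral sequence. In Section \ref{sec:gl} we regard the unipotent contributions as polynomial functors. The unit $-1$ does not kill them, but it halves the effect of their degree on the range, and this is enough for an induction. In Section \ref{sec:k} we obtain the rational statement from Suslin's theorem. In Section \ref{sec:special} we construct unstable classes in the homology of $\SL_n(\Z)$ and detect them in the cohomology of the algebra generated by the first Steenrod power. The use of the cohomology of a small Hopf algebra to detect unstable families is due to Randal-Williams \cite{rw:chrom} and Wang \cite{wang}; our detecting map is built from duality for polynomial rings. Two explicit calculations are deferred to an appendix.

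We leave one question open. Theorem \ref{thm:fail} bounds the slope of mod $p$ homology stability for $\SL_n(\Z)$ above by $1-\frac{2}{p(p-1)}$. Is this bound attained?

\subsection{Notation and conventions}
Rings are associative, unital and nonzero, but need not be commutative. The stable rank $\sr(A)$ is the least $s\geq 1$ such that every unimodular row $(a_0,\ldots,a_s)$ admits a unimodular shortening $(a_1+a_0b_1,\ldots,a_s+a_0b_s)$. It is the same for $A$ and its opposite ring. It equals $1$ for local rings, and is at most $\dim A+1$ for commutative noetherian rings.

$A^n$ is the right module of columns, and rows are linear forms on it. The coordinate forms are $x_1,\ldots,x_n$. We write $G_n:=\GL_n(A)$ and $E_n:=E_n(A)$. For $m\leq n$, the subgroup $G_m\subset G_n$ acts on the first $m$ coordinates.

\section{The complex $L_\bullet$ and the hyperhomology spectral sequence}\label{sec:l}

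In this section and the next, $A$ is a ring with $\sr(A)\leq s<\infty$.

For $0\leq k\leq n$ let $L_k=L_k(n)$ be the free abelian group on the sequences $f=(f_1,\ldots,f_k)$ of rows which can be completed to an invertible $n\times n$ matrix. Thus $L_0=\Z$. With the boundary
\[
\partial f=\sum_i(-1)^{i-1}(f_1,\ldots,\widehat{f_i},\ldots,f_k)
\]
and the action $g\cdot f=f\circ g^{-1}$, this is a complex of $G_n$-modules. The next lemma is known (\cite{ns}, \cite{schl}); we recall how it follows from van der Kallen's theorem.

\begin{lem}\label{lem:acyclic}
$\Ho_k(L_\bullet(n))=0$ for $k\leq n-s$.
\end{lem}
\begin{proof}
Let $L'_\bullet\supset L_\bullet$ be the analogous complex on all surjections $f:A^n\to A^k$. It is exact in degrees $\leq n-s$ by \cite[Theorem 2.6]{vdk}. Unimodular rows of length $>s$ are completable, so $L'_k=L_k$ for $k\leq n-s$. It remains to show that $\partial f\in\partial L_k$ for each generator $f$ of $L'_k$, where $k=n-s+1\geq1$.

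We may assume that $f_i=x_i$ for $i<k$. Then $f_k(w)=1$ for some $w$ supported on the last $s$ coordinates. After a substitution $x\mapsto x+w\sum_{i<k}b_ix_i$, the coefficient of $x_i$ in $f_k$ is $1$ for all $i<k$. Now $(x_n,f')$ is completable for every term $f'$ of $\partial f$, and $\partial f=\partial(x_n,\partial f)$.
\end{proof}

Let $n=m+k$. The group $G_n$ is transitive on the basis of $L_k$, and the stabilizer of $(x_{m+1},\ldots,x_n)$ is
\[
B_{m,k}:=\begin{bmatrix}G_m&*\\0&I_k\end{bmatrix}=\Hom(A^k,A^m)\rtimes G_m.
\]
By Shapiro's Lemma we obtain:

\begin{cor}\label{cor:ss}
For any $G_n$-module $M$ there is a spectral sequence
\[
E^1_{k,q}=\Ho_q(B_{n-k,k};M)\Longrightarrow\Ho_{k+q}(G_n;L_\bullet\otimes M),
\]
whose abutment vanishes in total degrees $\leq n-s$.
\end{cor}

\section{Polynomial functors and the homology of $\GL_n(A)$}\label{sec:gl}

\subsection{Polynomial functors}
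A \emph{functor} will mean a covariant functor $F$ from finitely generated free right $A$-modules to abelian groups. It is \emph{reduced} if $F(0)=0$. Every functor is the sum of the constant functor $F(0)$ and a reduced functor.

We recall some standard facts from \cite[Sections 8 and 9]{em}. The cross-effect $\cre_jF(N_1,\ldots,N_j)$ is a natural summand of $F(N_1\oplus\cdots\oplus N_j)$ and is exact in $F$. One says that $\deg F\leq j$ if $\cre_{j+1}F=0$. Equivalently, all $(j+1)$-fold differences of the maps $\alpha\mapsto F(\alpha)$ vanish. In that case $\cre_jF$ is additive in each variable. Functors of degree $\leq j$ are closed under subfunctors, quotients and extensions.

\begin{lem}\label{lem:parity}
Let $F$ take values in $\zh$-modules, and let $F=F^+\oplus F^-$ be its decomposition into eigenspaces of $F(-\mathrm{id})$.
\begin{enumerate}
\item $\Ho_\bullet(G_n;F^-(A^n))=0$.
\item If $\deg F\leq 2w+1$ then $\deg F^+\leq2w$.
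\end{enumerate}
\end{lem}
\begin{proof}
The central element $-I$ acts on the groups in (1) both trivially and as $-1$. On $\cre_{2w+1}F^+$, the map $-\mathrm{id}$ acts trivially by definition, and as $(-1)^{2w+1}$ by additivity in each variable.
\end{proof}

Fix $k\geq1$. An element $\phi$ of $U(N):=\Hom(A^k,N)$ acts on $N\oplus A^k$ by $u_\phi(y,z)=(y+\phi z,z)$. This action is natural in $N$. Hence, for any functor $F$, we have functors
\[
\Phi_b(N):=\Ho_b\big(U(N);F(N\oplus A^k)\big),\qquad b\geq0.
\]
They are reduced for $b>0$, and $\Phi_0(0)=F(A^k)$.

\begin{lem}\label{lem:degree}
Suppose that $\deg F\leq j$.
\begin{enumerate}
\item $\deg\Phi_b\leq j+b$.
\item If $j\geq1$ then $\deg\Phi_0\leq j-1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $J$ be the augmentation ideal of $\Z[U(N)]$. A product of $j+1$ operators $F(u_\phi)-1$ is a $(j+1)$-fold difference of $F$, so $J^{j+1}$ annihilates $F(N\oplus A^k)$. The powers of $J$ thus give a finite natural filtration. Its quotients $\Psi(N)$ have degree $\leq j$ and trivial $U(N)$-action.

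The functor $\Ho_b(U(N);\Z)$ has degree $\leq b$, since its $(b+1)$st cross-effect is the $b$th reduced homology of a smash product of $b+1$ connected spaces. A biadditive functor, such as $\otimes$ or $\mathrm{Tor}$, takes a pair of functors of degrees $\leq b$ and $\leq j$ to one of degree $\leq b+j$. By the universal coefficient theorem, $\Ho_b(U(N);\Psi(N))$ has degree $\leq b+j$. The long exact sequences of the filtration give the result.

(2) Let $N=N_1\oplus\cdots\oplus N_j$. As $\cre_{j+1}F=0$, the group $\cre_j\Phi_0(N_1,\ldots,N_j)$ is the image in $\Phi_0(N)$ of $\cre_jF(N_1,\ldots,N_j)$. The identity of $N_1$ is a sum of maps factoring through $A^k$. By additivity, $\cre_jF(N_1,\ldots,N_j)$ is therefore generated by the elements $\phi_*z$, with $\phi:A^k\to N_1$ and $z\in\cre_jF(A^k,N_2,\ldots,N_j)$. By additivity again, $\phi_*z=F(u_\phi)z-z$, and this vanishes in the coinvariants.
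\end{proof}

\subsection{The stability theorem}
Call an abelian group $\Lambda$ \emph{admissible} if either $\Lambda$ is a $\zh$-module or $2\in A^\times$. In both cases $\Ho_b(U(N);\Lambda)$ is a $\zh$-module for $b>0$.

\begin{thm}\label{thm:gl}
Let $A$ be a ring with $\sr(A)\leq s$.
\begin{enumerate}
\item If $\Lambda$ is admissible, then
\[
\Ho_d(\GL_n(A),\GL_{n-1}(A);\Lambda)=0\quad\mbox{for }d\leq n-s.
\]
\item If $F$ is a reduced functor of degree $\leq j$ with values in $\zh$-modules, then
\[
\Ho_d(\GL_n(A);F(A^n))=0\quad\mbox{for }d\leq n-s-\lfloor j/2\rfloor.
\]
\end{enumerate}
\end{thm}

Vanishing theorems of the type (2) in the limit $n\to\infty$ go back to Betley \cite{betley}; we do not use them. We write $(1)_n$ and $(2)_n$ for the two statements in rank $n$. They are vacuous for $n=0$, and the theorem follows by induction from Lemmas \ref{lem:one} and \ref{lem:two} below.

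\begin{lem}\label{lem:stab}
Assume $(2)_m$, and let $k\geq1$. Suppose either that $w=0$ and $F$ is an admissible constant functor, or that $w\geq1$ and $F$ has degree $\leq2w$ and values in $\zh$-modules. Let $G_m$ act trivially on $F(A^k)$. Then the map
\[
\iota:\Ho_q(G_m;F(A^k))\to\Ho_q(B_{m,k};F(A^m\oplus A^k))
\]
induced by the inclusions is bijective for $q\leq m-s-w+1$.
\end{lem}
\begin{proof}
Consider the Hochschild--Serre spectral sequence
\[
E^2_{a,b}=\Ho_a(G_m;\Phi_b(A^m))\Longrightarrow \Ho_{a+b}(B_{m,k};F(A^m\oplus A^k))
\]
in total degrees $a+b\leq m-s-w+1$.

If $b\geq1$, then $b-1\geq\lfloor b/2\rfloor$, so $a\leq m-s-\lfloor(2w+b)/2\rfloor$. Thus $E^2_{a,b}=0$ by Lemma \ref{lem:degree} (1) and $(2)_m$. The reduced part of $\Phi_0$ is zero if $w=0$, and has degree $\leq2w-1$ otherwise. By $(2)_m$ its homology vanishes for $a\leq m-s-(w-1)$.

So only the summands $\Ho_a(G_m;F(A^k))$ of the bottom row remain. Hence the projection to $\Ho_q(G_m;F(A^k))$ is injective in the stated range. It is a left inverse of $\iota$, so both maps are bijective.
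\end{proof}

The chain map in the next proof is that of Nesterenko and Suslin \cite{ns}.

\begin{lem}\label{lem:one}
If $(2)_m$ holds for all $m<n$, then $(1)_n$ holds.
\end{lem}
\begin{proof}
We may assume $1\leq d\leq n-s$, so that $n\geq2$. We omit the coefficients $\Lambda$. Put $y=x_{n-1}$, $y'=x_n$ and
\[
z:=(y,y')-(y,y+y')+(y',y+y')\in L_2(n).
\]
This is a cycle, so concatenation with $z$ is a $G_{n-2}$-equivariant chain map $\psi:L_{\bullet-2}(n-2)\to L_\bullet(n)$. For $k\geq2$ and $m=n-k$ it induces a map
\[
\Ho_q(B_{m,k-2})\to\Ho_q(B_{m,k})
\]
of $E^1$-terms. This commutes with the maps from $\Ho_q(G_m)$. Indeed, $\psi(x_{m+1},\ldots,x_{n-2})$ is a combination, with coefficients of sum $1$, of translates of $(x_{m+1},\ldots,x_n)$ by matrices which centralize $G_m$. By Lemma \ref{lem:stab}, the map is therefore bijective for $k+q\leq n-s+1$.

Let $L_{\leq1}\subset L_\bullet(n)$ be the subcomplex in degrees $0$ and $1$. Comparing spectral sequences, we find that the composite
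\[
\Ho_{d-1}(G_{n-2};L_\bullet(n-2))\xrightarrow{\psi}\Ho_{d+1}(G_n;L_\bullet)\to\Ho_{d+1}(G_n;L_\bullet/L_{\leq1})
\]
is surjective. Hence so is the second arrow, and $\Ho_d(G_n;L_{\leq1})$ injects into $\Ho_d(G_n;L_\bullet)=0$. But $\Ho_d(G_n;L_{\leq1})=\Ho_d(G_n,B_{n-1,1})$. Finally, $\Ho_d(B_{n-1,1},G_{n-1})=0$ by Lemma \ref{lem:stab}, and the exact sequence of the triple finishes the proof.
\end{proof}

\begin{lem}\label{lem:two}
If $(1)_m$ holds for all $m\leq n$ and $(2)_m$ holds for all $m<n$, then $(2)_n$ holds.
\end{lem}
\begin{proof}
Let $w=\lfloor j/2\rfloor$ and $d\leq n-s-w$. By Lemma \ref{lem:parity} we may assume that $\deg F\leq2w$. A reduced functor of degree $0$ is zero, so we may also assume $w\geq1$. We use Corollary \ref{cor:ss} with $M=F(A^n)$.

Deleting coordinates, with alternating signs, makes the groups $F(A^k)$, $k\geq0$, into a complex. It is contracted by the maps induced by $A^k\to A^{k+1}$, $v\mapsto(0,v)$. Give it the trivial $G_n$-action. Then for each $q$ the groups $Y_{k,q}:=\Ho_q(G_n;F(A^k))$ form an exact complex, with $Y_{0,q}=0$. The maps
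\[
L_k\otimes F(A^n)\to F(A^k),\qquad f\otimes z\mapsto F(f)z,
\]
are equivariant and commute with the boundaries. They induce chain maps $\rho:E^1_{\bullet,q}\to Y_{\bullet,q}$.

The composite $\rho\circ\iota$ is the stabilization map from $G_{n-k}$ to $G_n$ with constant coefficients $F(A^k)$. By hypothesis it is surjective for $k+q\leq n-s+1$ and bijective for $k+q\leq n-s$.

Now let $k\geq1$ and $k+q=d+1$. Then $k+q\leq n-s-w+1\leq n-s$. By Lemma \ref{lem:stab}, $\rho$ is bijective on $E^1_{k,q}$, and it is surjective on $E^1_{k+1,q}$. Consequently every $z\in E^1_{k,q}$ for which $\rho z$ is a cycle lies in the image of $d^1$. This gives $E^2_{k,q}=0$. When $k=1$ it applies to all $z$, so $d^1:E^1_{1,d}\to E^1_{0,d}$ is zero.

Thus no nonzero differential reaches position $(0,d)$, and
\[
\Ho_d(G_n;F(A^n))=E^1_{0,d}=E^\infty_{0,d}=0.\qedhere
\]
\end{proof}

\section{Connection with unstable $K$-theory}\label{sec:k}

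In this section homology has coefficients in $\Q$, and $E:=\bigcup_nE_n$.

For a partial order $\sigma$ on $\{1,\ldots,n\}$, let $T^\sigma(A)$ be the group of matrices with diagonal entries $1$ whose $(i,j)$-entry is zero unless $i\leq_\sigma j$. Let
\[
X_n=X_n(A):=\bigcup_\sigma BT^\sigma(A)\subset BE_n.
\]
Let $V_n\to X_n$ be the pullback of the universal cover of $BE_n$. It is connected, and is the identity component of Volodin's space. Put $X=\bigcup X_n$ and $V=\bigcup V_n$.

\begin{thm}[Suslin, \cite{sus:equiv}, \cite{sus:stab}]\label{thm:suslin}
The space $X$ is acyclic, and $E$ acts trivially on the homology of $V$. The map $\pi_r(V_n)\to\pi_r(V_{n+1})$ is surjective for $r\leq n-\sr(A)$ and bijective for $r<n-\sr(A)$.
\end{thm}

\begin{lem}\label{lem:compare}
Let $0\leq r\leq n-\sr(A)$, and suppose that $\widetilde\Ho_d(X_n)=0$ for $d<r$. Then $\Ho_d(E,E_n)=0$ for $d\leq r$, and the natural map
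\[
\kappa:\widetilde\Ho_r(X_n)\cong\Ho_{r+1}(X,X_n)\to\Ho_{r+1}(E,E_n)
\]
is surjective. It is bijective if $r<n-\sr(A)$.
\end{lem}
\begin{proof}
Let $Y=V/E_n$, so that $X_n\to X$ factors through $Y$. The map $X_n=V_n/E_n\to Y$ is $(n-\sr(A))$-connected, because $V_n\to V$ is. The map $Y\to X$ is the homotopy pullback of $BE_n\to BE$. Thus there is a relative Serre spectral sequence
\[
\Ho_a(E,E_n)\otimes\Ho_b(V)\Longrightarrow\Ho_{a+b}(X,Y)\cong\widetilde\Ho_{a+b-1}(Y).
\]
Its abutment vanishes in degrees $\leq r$. By induction on $a$ we get $\Ho_a(E,E_n)=0$ for $a\leq r$, and then $\widetilde\Ho_r(Y)\cong\Ho_{r+1}(E,E_n)$. The assertions about $\kappa$ follow from the connectivity of $X_n\to Y$.
\end{proof}

For a $\Q$-algebra $R$, let $\mathfrak t^\sigma(R)$ be the Lie algebra of $T^\sigma(R)$. Let
\[
\mathfrak x_n(R):=\sum_\sigma{\textstyle\bigwedge}_\Q^\bullet\,\mathfrak t^\sigma(R),
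\]
a subcomplex of the Chevalley--Eilenberg complex of $\mathfrak{gl}_n(R)$. The rational chains of a uniquely divisible nilpotent group are functorially quasi-isomorphic to those of its Lie algebra, and this gives $\Ho_\bullet(X_n(R))\cong\Ho_\bullet(\mathfrak x_n(R))$ (see \cite[Section 5]{sw}). The maps $T^\sigma(A)\to T^\sigma(A\otimes\Q)$ are rational homology isomorphisms, by induction along a central series. By the Mayer--Vietoris spectral sequence we obtain
\begin{equation}\label{eq:lie}
\Ho_\bullet(X_n(A))\cong\Ho_\bullet(\mathfrak x_n(A\otimes\Q)),
\end{equation}
compatibly with conjugation by diagonal matrices.

\begin{lem}\label{lem:weights}
If $A$ has a unit $u$ whose image in $A\otimes\Q$ is $2$, then $\kappa=0$.
\end{lem}
\begin{proof}
Let $T\subset E_n$ be generated by the diagonal matrices $t_{ij}$ with $u$ in position $i$ and $u^{-1}$ in position $j$. The map $\kappa$ commutes with conjugation by $T$, and $T$ acts trivially on its target.

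The complex $\mathfrak x_n(A\otimes\Q)$ is graded by weights $\lambda\in\Z^n$, and $t_{ij}$ acts in weight $\lambda$ as $2^{\lambda_i-\lambda_j}$. In positive degrees, each weight is a nonempty sum of roots which are all positive for one ordering. It is therefore nonzero, with $\sum\lambda_i=0$, and so is not constant. Thus the source of $\kappa$ is a sum of nontrivial characters of $T$.
\end{proof}

The following statement involves neither units nor stable rank.

\begin{prop}\label{prop:xn}
For every ring $A$, we have $\widetilde\Ho_d(X_n(A);\Q)=0$ for $d\leq n-2$.
\end{prop}
\begin{proof}
First let $A$ be a local $\Q$-algebra. If $r\leq n-2$ were the least degree with $\widetilde\Ho_r(X_n)\neq0$, then $\kappa$ would be both bijective and zero, by Lemmas \ref{lem:compare} and \ref{lem:weights}. So the statement holds in this case.

Next let $R$ be a free associative $\Q$-algebra, with augmentation ideal $J$. The complex $\mathfrak x_n(R)$ is graded by total word length. Its part of length $\ell$ is the same as for the local algebra $R/J^{\ell+1}$. So the statement holds for $R$, by \eqref{eq:lie}.

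In general, let $R_\bullet\to A\otimes\Q$ be the standard simplicial resolution by iterated tensor algebras. It has an extra degeneracy as an augmented simplicial vector space, and each term of $\mathfrak x_n(R)$ is a functor of the vector space underlying $R$. Hence the total complex of $\mathfrak x_n(R_\bullet)$ is quasi-isomorphic to $\mathfrak x_n(A\otimes\Q)$. By the free case, its reduced homology vanishes in degrees $\leq n-2$.
\end{proof}

\begin{thm}\label{thm:rat}
Let $A$ be a ring with $\sr(A)\leq s$. Suppose that $s\geq2$, or that $A$ has a unit as in Lemma \ref{lem:weights}. Then
\[
\Ho_d(E_n(A),E_{n-1}(A);\Q)=0\quad\mbox{for }d\leq n-s,
\]
and $(\mathrm{B}_s)$ holds after tensoring with $\Q$.
\end{thm}
\begin{proof}
Let $n\geq s$. By Proposition \ref{prop:xn}, Lemma \ref{lem:compare} applies with $r=n-s$. The surjection $\kappa$ is zero: by the same proposition if $s\geq2$, and by Lemma \ref{lem:weights} otherwise. Thus $\Ho_d(E,E_n)=0$ for $d\leq n-s+1$. The first assertion now follows from the exact sequence
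\[
\Ho_{d+1}(E,E_n)\to\Ho_d(E_n,E_{n-1})\to\Ho_d(E,E_{n-1}).
\]
The second follows from the rational Whitehead theorem, since $BE_n^+$ is simply connected for $n\geq3$.
\end{proof}

\section{Special elements in the homology of $\SL_n(\Z)$}\label{sec:special}

Fix an odd prime $p$ and put $\F=\F_p$. Tensor products are now over $\F$, and complexes are graded cohomologically. Let $\PP:=\F[D]/(D^p)$, a Hopf algebra in which $D$ is primitive. Recall that
\[
\Ho^\bullet(\PP):=\Ext^\bullet_\PP(\F,\F)=\F[\beta]\otimes{\textstyle\bigwedge}(\alpha),\qquad|\alpha|=1,\quad|\beta|=2.
\]

\subsection{The map $c$}
Let $\Gamma$ be a group with a homomorphism to $\GL_n(\F)$. It acts on the symmetric algebra $S$ of $\F^n$. Let $D$ be the derivation of $S$ with $Dv=v^p$ for $v\in\F^n$. It commutes with $\Gamma$. The derivation $D^p$ vanishes on $\F^n$, and hence is zero.

By an \emph{equivariant module} we mean an $S$-module with a semilinear action of $\Gamma$, together with an operator $D$ which commutes with $\Gamma$, obeys the Leibniz rule and satisfies $D^p=0$. These are the modules over the smash product $\widehat S$ of $S$ with the Hopf algebra $\F[\Gamma]\otimes\PP$.

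Let $\chi$ be the residue field $\F$ of $S$ at the origin, with $D=0$ and with $\Gamma$ acting by $\det^{-1}$. The Koszul complex shows that $\Ext^i_S(\F,S)$ is zero for $i\neq n$ and is $\chi$ for $i=n$. It follows from the spectral sequence
\[
\Ext^a_{\F[\Gamma]\otimes\PP}\big(\chi,\Ext^b_S(\F,S)\big)\Longrightarrow\Ext^{a+b}_{\widehat S}(\chi,S)
\]
that the forgetful map is an isomorphism
\begin{equation}\label{eq:ext}
\Ext^n_{\widehat S}(\chi,S)\cong\Ext^n_S(\F,S)\cong\F.
\end{equation}
A complex $K=(S=K^0\to\cdots\to K^n)$ of equivariant modules will be called \emph{fundamental} if it is part of an exact sequence
\[
0\to S\to K^1\to\cdots\to K^n\to\chi\to0
\]
whose class in \eqref{eq:ext} is nonzero. Such complexes exist, and their classes agree up to nonzero scalars.

Write $C(\Gamma;-)$ for the bar complex. The augmentation of $K^0=S$ gives a chain map $K\to\F$. Given $\theta\in\Ho_d(\Gamma;\chi)$, we define $c(\theta)\in\Ho^{n-d}(\PP)$ to be the composite
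\begin{equation}\label{eq:c}
\F[d-n]\xrightarrow{\theta}C(\Gamma;\chi)[-n]\xleftarrow{\simeq}C(\Gamma;K)\to C(\Gamma;\F)\to\F
\end{equation}
in the derived category of $\PP$-modules. The first arrow is given by a cycle representing $\theta$; it is $\PP$-linear because $D$ is zero on its target. The composite depends on $K$ only through its class. So $c$ is well defined up to a nonzero scalar, and we write $\doteq$ for equality up to such a scalar.

\begin{lem}\label{lem:c}\
\begin{enumerate}
\item If $c(\theta)\neq0$, then $\theta$ has nonzero image in $\Ho_d(\GL_n(\F);\chi)$.
\item For the block sum of $\Gamma\to\GL_n(\F)$ and $\Gamma'\to\GL_{n'}(\F)$ we have $c(\theta\times\theta')\doteq c(\theta)c(\theta')$.
\end{enumerate}
\end{lem}
\begin{proof}
A fundamental complex for $\GL_n(\F)$ is also fundamental for $\Gamma$, which gives (1).

If $K$ and $K'$ are fundamental, then so is $K\otimes K'$. Indeed, its class over $S\otimes S'$ is the external product of the two classes, which is nonzero by the K\"unneth formula for Koszul complexes. With this choice, \eqref{eq:c} for $\theta\times\theta'$ is the tensor product of the morphisms for $\theta$ and $\theta'$.
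\end{proof}

\subsection{The elements $\theta_\alpha$ and $\theta_\beta$}
Let $\Gamma_\alpha\cong\Z^{p-2}$ be the subgroup of $\SL_{p-1}(\Z)$ consisting of the matrices $\left[\begin{smallmatrix}I&*\\0&1\end{smallmatrix}\right]$. Let $\theta_\alpha\in\Ho_{p-2}(\Gamma_\alpha;\F)$ be its fundamental class. Lemma \ref{lem:calc1} below shows that
\[
c(\theta_\alpha)\doteq\alpha.
\]
Let $\pi$ be cyclic of order $p$. Permuting $p$ blocks cyclically, we obtain the wreath product $\Gamma_\beta:=\Gamma_\alpha^p\rtimes\pi\subset\SL_{p(p-1)}(\Z)$.

\begin{prop}\label{prop:beta}
There is a class $\theta_\beta\in\Ho_{p(p-1)-2}(\Gamma_\beta;\F)$ with $c(\theta_\beta)\doteq\beta$.
\end{prop}
\begin{proof}
Let $W$ be the periodic free resolution of $\F$ over $\F[\pi]$. For a complex $Y$ of $\PP$-modules, put
\[
\mathcal E(Y):=W\otimes_{\F[\pi]}Y^{\otimes p}.
\]
This functor preserves quasi-isomorphisms, so it acts on the derived category. For a complex $K$ of $\F[\Gamma_\alpha]\otimes\PP$-modules, $\mathcal E(C(\Gamma_\alpha;K))$ is naturally equivalent to $C(\Gamma_\beta;K^{\otimes p})$. This is because $W\otimes P^{\otimes p}$ is a free resolution for $\Gamma_\beta$ whenever $P$ is one for $\Gamma_\alpha$.

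If $K$ is fundamental for $\Gamma_\alpha$, then $K^{\otimes p}$ is fundamental for $\Gamma_\beta$, as in Lemma \ref{lem:c}. (The group $\pi$ necessarily acts trivially on its one-dimensional cohomology.) Now apply $\mathcal E$ to the diagram \eqref{eq:c} for $\theta_\alpha$, and compose with the augmentation $\mathcal E(\F)\to\F$. The result is
\[
\mathcal E(\F[-1])\to C(\Gamma_\beta;\F)[-p(p-1)]\xleftarrow{\simeq}C(\Gamma_\beta;K^{\otimes p})\to\F,
\]
where the first arrow is a map of complexes on which $D=0$. Up to a nonzero scalar, the composite is $\mathcal E(\alpha)$ followed by the augmentation.

By Lemma \ref{lem:calc2}, there is a cycle $\F[-2]\to\mathcal E(\F[-1])$ on which this composite is a nonzero multiple of $\beta$. We take $\theta_\beta$ to be the image of that cycle.
\end{proof}

\begin{thm}\label{thm:fail}
Let $A$ be a ring admitting a homomorphism to $\F_p$, where $p$ is odd. Let $r\geq1$ and $n=rp(p-1)$. Then the map
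\[
\Ho_{n-2r}(E_n(A);\F_p)\to\Ho_{n-2r}(E_{n+1}(A);\F_p)
\]
is not injective.
\end{thm}
\begin{proof}
We have $\Gamma_\beta^r\subset\SL_n(\Z)=E_n(\Z)$. Let $\theta\in\Ho_{n-2r}(E_n(A);\F)$ be the image of the $r$-fold product $\theta_\beta\times\cdots\times\theta_\beta$. Since $E_n(A)$ acts trivially on $\chi$, there is a map
\[
h:\Ho_{n-2r}(E_n(A);\F)\to\Ho_{n-2r}(\GL_n(\F);\chi).
\]
As $\beta^r\neq0$, Lemma \ref{lem:c} and Proposition \ref{prop:beta} give $h(\theta)\neq0$.

Let $t_*$ be induced by conjugation by $t=\mathrm{diag}(-1,1,\ldots,1)$. Since $t$ acts on $\chi$ as $-1$, we have $h(t_*\theta)=-h(\theta)$. Hence $\theta-t_*\theta\neq0$. However, $\mathrm{diag}(t,-1)$ lies in $E_{n+1}(A)$ and induces the same automorphism of $E_n(A)$ as $t$. So $\theta-t_*\theta$ maps to zero.
\end{proof}

\section{Examples and applications}

\begin{cor}\label{cor:bass}
Let $A$ be a commutative noetherian ring of finite Krull dimension, and let $s=\dim A+1$. Then $(\mathrm{H}_s)$ holds with coefficients in $\zh$, and $(\mathrm{B}_s)$ holds after tensoring with $\Q$.
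\end{cor}
\begin{proof}
Apply Theorems \ref{thm:gl} and \ref{thm:rat}. If $s=1$, then $A$ is artinian, so it is a finite product of $\Q$-algebras and rings of positive characteristic. The element which is $2$ in the former factors and $1$ in the latter is a unit as in Lemma \ref{lem:weights}.
\end{proof}

\begin{cor}\label{cor:fail}
Suppose that $A$ admits a homomorphism to $\F_p$, where $p$ is odd. Then for no integer $s$ does $(\mathrm{B}_s)$ hold after tensoring with $\Z_{(p)}$.
\end{cor}
\begin{proof}
Choose $r\geq1$ with $2r\geq s$, and let $n=rp(p-1)$. If $(\mathrm{B}_s)$ held $p$-locally, the map $BE_n^+\to BE_{n+1}^+$ would be $p$-locally $(n+1-s)$-connected. It would then be injective on mod $p$ homology in degrees $\leq n-s$, contrary to Theorem \ref{thm:fail}.
\end{proof}

\begin{exa}
Let $A=\Z$ and $p=3$. For every $r\geq1$, the map
\[
\Ho_{4r}(\SL_{6r}(\Z);\F_3)\to\Ho_{4r}(\SL_{6r+1}(\Z);\F_3)
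\]
has a nonzero kernel. The corresponding map for general linear groups is an isomorphism, since $\sr(\Z)=2$. The case $r=1$ already contradicts $(\mathrm{B}_2)$.
\end{exa}

\begin{exa}
Let $A$ be the coordinate ring of an affine variety of dimension $\delta$ over a finite field of odd characteristic. Then $\Ho_d(\GL_n(A);\Z)\to\Ho_d(\GL(A);\Z)$ is surjective for $n\geq d+\delta$ and bijective for $n\geq d+\delta+1$, just as over an infinite field.
\end{exa}

\appendix

\section{The calculation of two extension classes}

\begin{lem}\label{lem:calc1}
$c(\theta_\alpha)\neq0$ in $\Ho^1(\PP)$.
\end{lem}
\begin{proof}
Put $m=p-2$ and write $S=\F[y_1,\ldots,y_m,x]$. The generator $\gamma_i$ of $\Gamma_\alpha$ fixes each $y_j$ and sends $x$ to $x+y_i$. For $I\subset\{1,\ldots,m\}$ let $y_I=\prod_{i\in I}y_i$, and put $y=y_1\cdots y_m$.

The Koszul complex on the $y_i$, with differentials given by signed inclusions, is an exact sequence
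\begin{equation}\label{eq:kos}
0\to S\to\bigoplus_{|I|=1}y_I^{-1}S\to\cdots\to y^{-1}S\to\F[x]\to0.
\end{equation}
The last map sends $y^{-1}f$ to the class of $f$ in $\F[x]=S/(y_1,\ldots,y_m)$. The sequence is equivariant, because $D(y_I^{-1})=-y_I^{-1}\sum_{i\in I}y_i^{p-1}$. We splice it with
\begin{equation}\label{eq:x}
0\to\F[x]\to x^{-1}\F[x]\to\F\to0,
\end{equation}
on which $\Gamma_\alpha$ acts trivially. Over $S$, the class of the splice is, up to sign, the external product of the Koszul classes of $\F[y_1,\ldots,y_m]$ and $\F[x]$. So the splice is fundamental.

It follows that $c(\theta_\alpha)$ is, up to a nonzero scalar, the pushout of \eqref{eq:x} along the $\PP$-linear map
\[
\lambda:\F[x]\xrightarrow{\theta_\alpha\otimes-}\Ho_m(\Gamma_\alpha;\F[x])\to\Ho_0(\Gamma_\alpha;S)\to\F.
\]
Here the middle arrow is the iterated connecting homomorphism of \eqref{eq:kos}.

We compute $\Ho_\bullet(\Gamma_\alpha;M)$ from the complex $\bigwedge(t_1,\ldots,t_m)\otimes M$ with differential $\sum_i\partial/\partial t_i\otimes(\gamma_i-1)$. Let $\Delta_I=\prod_{i\in I}(\gamma_i-1)$, and let $I'$ be the complement of $I$. For $f\in\F[x]\subset S$, the polynomial $\Delta_If$ is divisible by $y_I$, so $y^{-1}\Delta_If\in y_{I'}^{-1}S$. The successive lifts which define the connecting homomorphism are therefore
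\[
\sum_{|I|=i}\pm\,t_{I'}\otimes y^{-1}\Delta_If,\qquad i=0,\ldots,m.
\]
Thus $\lambda(f)$ is, up to sign, the constant term of $y^{-1}(\gamma_1-1)\cdots(\gamma_m-1)f$. In particular $\lambda(x^m)=\pm m!\neq0$.

Since $D(x^{-1})=-x^m$, the operator $D$ is nonzero on the pushout. So the pushout does not split.
\end{proof}

The next lemma is a form of the well-known relation between $\alpha$, $\beta$ and the Steenrod operations in the cohomology of a Hopf algebra (see \cite{liu}). We give a direct proof. Let $e_j$ be the generator of $W$ in homological degree $j$. If $\tau$ generates $\pi$, then $de_j$ is $e_{j-1}(\tau-1)$ for odd $j$, and $e_{j-1}\sum_i\tau^i$ for even $j>0$. Let $w$ generate $\F[-1]$.

\begin{lem}\label{lem:calc2}
The composite
\[
\F[-2]\xrightarrow{e_{p-2}\otimes w^{\otimes p}}\mathcal E(\F[-1])\xrightarrow{\mathcal E(\alpha)}\mathcal E(\F)\to\F
\]
is a nonzero element of $\Ho^2(\PP)$.
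\end{lem}
\begin{proof}
Let $N$ be the complex with basis $u$ in degree $0$ and $v,w$ in degree $1$, where $du=v$, $Dw=v$ and $Du=Dv=0$. Up to a nonzero scalar, $\alpha$ is the morphism $\F[-1]\xleftarrow{\simeq}N\to\F$ given by the coefficients of $w$ and of $u$. The induced map $\epsilon:\mathcal E(N)\to\F$ takes the coefficient of $e_0\otimes u^{\otimes p}$.

The minimal resolution of $\F$ over $\PP$ has differentials $D,D^{p-1},D,\ldots$. We lift the given cycle to a chain map from this resolution to $\mathcal E(N)$. This amounts to taking $z_0=e_{p-2}\otimes w^{\otimes p}$ and choosing $z_1,z_2,\ldots$ in the kernel of $\mathcal E(N)\to\mathcal E(\F[-1])$ with
\[
dz_1=Dz_0,\qquad dz_2=D^{p-1}z_1,\qquad\ldots.
\]
That kernel is acyclic and contains the image of $D$, so any partial choice extends. By minimality of the resolution, we need only show that $\epsilon(z_2)\neq0$.

Since $p$ is odd, $\tau$ permutes $p$ factors of degree $1$ without a sign. We can therefore take $z_1=e_{p-1}\otimes v\otimes w^{\otimes(p-1)}$. Then
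\[
D^{p-1}z_1=(p-1)!\,e_{p-1}\otimes v^{\otimes p}=-e_{p-1}\otimes v^{\otimes p}.
\]
Let $N_0\subset N$ be the acyclic subcomplex spanned by $u$ and $v$, and choose $z_2$ in $\mathcal E(N_0)$. The complex $N_0^{\otimes p}$ is an exact sequence
\[
0\to\F u^{\otimes p}\to M^1\to\cdots\to M^{p-1}\to\F v^{\otimes p}\to0.
\]
Each $M^i$ is free over $\F[\pi]$, since $\pi$ permutes the $i$-element subsets of a $p$-element set freely. Hence the iterated connecting homomorphism
\[
\Ho_{p-1}(\pi;\F v^{\otimes p})\to\Ho_0(\pi;\F u^{\otimes p})
\]
is injective. The components of $z_2$ are successive lifts computing its value on the nonzero class $e_{p-1}\otimes v^{\otimes p}$. That value is $\pm\epsilon(z_2)$, so $\epsilon(z_2)\neq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bass} H. Bass. Some problems in ``classical'' algebraic $K$-theory. In \emph{Algebraic $K$-theory II}, Lecture Notes in Math. 342, Springer, 1973.

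\bibitem{bnp} C. P. Bendel, D. K. Nakano and C. Pillen. On the vanishing ranges for the cohomology of finite groups of Lie type. \emph{Int. Math. Res. Not.} (2012), 2817--2866.

\bibitem{bms} C. Bernard, J. Miller and R. J. Sroka. Partial bases and homological stability of $\GL_n(R)$ revisited. Preprint, 2024.

\bibitem{betley} S. Betley. Homology of $\mathrm{Gl}(R)$ with coefficients in a functor of finite degree. \emph{J. Algebra} 150 (1992), 73--86.

\bibitem{ch} R. Cuitun Coronado and K. Hutchinson. Bloch groups of rings. arXiv:2201.04996.

\bibitem{em} S. Eilenberg and S. Mac Lane. On the groups $H(\Pi,n)$, II. \emph{Ann. of Math.} 60 (1954), 49--139.

\bibitem{gkrw} S. Galatius, A. Kupers and O. Randal-Williams. $E_\infty$-cells and general linear groups of finite fields. arXiv:1810.11931.

\bibitem{guin} D. Guin. Homologie du groupe lin\'eaire et $K$-th\'eorie de Milnor des anneaux. \emph{J. Algebra} 123 (1989), 27--59.

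\bibitem{ht} K. Hutchinson and L. Tao. Homology stability for the special linear group of a field and Milnor--Witt $K$-theory. arXiv:0811.2110.

\bibitem{vdk:schur} W. van der Kallen. The Schur multipliers of $\SL(3,\Z)$ and $\SL(4,\Z)$. \emph{Math. Ann.} 212 (1974), 47--49.

\bibitem{vdk} W. van der Kallen. Homology stability for linear groups. \emph{Invent. Math.} 60 (1980), 269--295.

\bibitem{kmp} A. Kupers, J. Miller and P. Patzt. Improved homological stability for certain general linear groups. \emph{Proc. London Math. Soc.} 125 (2022).

\bibitem{lisun} J.-S. Li and B. Sun. Low degree cohomologies of congruence groups. \emph{Sci. China Math.} 62 (2019).

\bibitem{liu} A. Liulevicius. The factorization of cyclic reduced powers by secondary cohomology operations. \emph{Mem. Amer. Math. Soc.} 42 (1962).

\bibitem{ns} Yu. P. Nesterenko and A. A. Suslin. Homology of the general linear group over a local ring, and Milnor's $K$-theory. \emph{Math. USSR-Izv.} 34 (1990), 121--145.

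\bibitem{rw:ded} O. Randal-Williams. Homological stability for general linear groups over Dedekind domains. Preprint, 2024.

\bibitem{rw:chrom} O. Randal-Williams. A chromatic approach to homological stability. Preprint, 2025.

\bibitem{schl} M. Schlichting. Euler class groups, and the homology of elementary and special linear groups. \emph{Adv. Math.} 320 (2017), 1--81.

\bibitem{sus:equiv} A. A. Suslin. On the equivalence of $K$-theories. \emph{Comm. Algebra} 9 (1981), 1559--1566.

\bibitem{sus:stab} A. A. Suslin. Stability in algebraic $K$-theory. In \emph{Algebraic $K$-theory, Part I (Oberwolfach, 1980)}, Lecture Notes in Math. 966, Springer, 1982, 304--333.

\bibitem{sw} A. A. Suslin and M. Wodzicki. Excision in algebraic $K$-theory. \emph{Ann. of Math.} 136 (1992), 51--122.

\bibitem{wang} K. Wang. Periodic families in the homology of $\GL_n(\F_2)$. Preprint.

\end{thebibliography}
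\end{document}
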